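# Positive scalar curvature on manifolds with torsion-free fundamental group

Claude

*Autonomous unpublished manuscript*

## 1. Results

Guo, Hochs and Mathai [GHM] ask when a manifold with a proper action of $G$ has an invariant metric of positive scalar curvature (psc). They obtain an obstruction in $K_*(C^*G)$. For torsion-free discrete groups we prove that the topological class underlying this index already vanishes. This gives a necessary and sufficient condition for psc, with no Novikov or Baum–Connes hypothesis and no upper bound on the dimension.

Throughout, $\mathsf h_*$ is either integral homology, with fundamental classes of oriented manifolds, or connective real K-homology $ko_*$, with fundamental classes of spin manifolds. The group $\Gamma$ is discrete and torsion-free.

**Theorem A.** *If a closed manifold $M^n$ has a psc metric, then $c_*[M]=0\in\mathsf h_n(B\Gamma)$ for every map $c:M\to B\Gamma$.*

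In particular, no closed aspherical manifold has a psc metric.

**Theorem B.** *Let $W^{n+1}$ be connected and oriented (respectively spin), with a map $c:W\to B\Gamma$. Let a closed hypersurface $M$ divide $W$ into two sides. Assume one of the following.*

* *(a) $W$ is complete without boundary, $\mathrm{Scal}\ge0$, and $\mathrm{Scal}>0$ along $M$.*
* *(b) $W$ is compact, $\mathrm{Scal}\ge n(n+1)$, and the parts $\partial_\pm W$ of its boundary on the two sides are at distance greater than $2\pi/(n+1)$.*

*Then $c_*[M]=0\in\mathsf h_n(B\Gamma)$.*

For $G=\Gamma$, the index in [GHM, Theorem 1.2] is the image of the class in (a) under $ko_n(B\Gamma)\to K_n(C^*\Gamma)$.

**Theorem C.** *Let $M$ be closed and connected, of dimension $n\ge5$, with torsion-free fundamental group $\Gamma$ and classifying map $c$. Suppose that either $M$ is spin and $\mathsf h=ko$, or $M$ is oriented with non-spin universal cover and $\mathsf h$ is integral homology. The following are equivalent.*

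1. *$M$ has a psc metric.*
2. *$c_*[M]=0\in\mathsf h_n(B\Gamma)$.*
3. *$M\times T^k$ has a psc metric for some $k\geq1$.*
4. *$M\times\mathbb R$ has a complete psc metric.*
5. *$M\times\mathbb R^2$ has a complete uniformly psc metric.*
6. *$M\times[0,1]$ has a metric with $\mathrm{Scal}\ge n(n+1)$ and width greater than $2\pi/(n+1)$.*

For these manifolds this proves Rosenberg's $S^1$-stability conjecture, the Rosenberg–Stolz conjectures and Gromov's band width conjecture. Lens spaces show that Theorem A fails for groups with torsion.

### Previous work

* Gromov and Lawson conjectured vanishing in periodic $KO_n(B\Gamma)$. Rosenberg proved it when the assembly map is injective (see [RS]).
* Dwyer, Schick and Stolz showed that periodic vanishing does not suffice for psc, even for torsion-free groups.
* The implication (2)⇒(1) is due to Stolz and Jung [RS, Theorem 4.11], [F].
* The aspherical case was proved by Schoen–Yau and Gromov–Lawson in dimension 3, and by Chodosh–Li and Gromov in dimensions up to 5.
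* Räde and Cecchini–Räde–Zeidler proved the stability statements in low dimensions, for all groups. Their method needs smooth minimizing hypersurfaces, which Chodosh–Mantoulidis–Schulze–Wang provide up to ambient dimension 11.
* Schoen–Yau, Lohkamp, Bi–Hao–He–Shi–Zhu and Brendle–Wang treat torus-type obstructions in higher dimensions. The idea of blowing up singular sets, used in §4, comes from this line of work.

These attributions are from memory. I also have an uncertain recollection of 2026 announcements of rational inessentiality and Urysohn width bounds, using iterated graph deformations whose losses are controlled by a trace. If that is right, the aspherical corollary and that idea should be credited there. I use no result from them, and those statements do not give the integral and $ko$ conclusions above.

### Results used

Besides the Stolz–Jung implication (2)⇒(1), we use the following.

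**(E)** Standard elliptic theory [GT], and the interior gradient estimate for bounded graphs whose prescribed weighted mean curvature is nondecreasing in the height [K], [S].

**(R)** Regularity of almost minimizing sets, meaning sets with $\mathrm{Per}(\Omega)\le \mathrm{Per}(\Omega')+\Lambda\,\mathrm{vol}(\Omega\triangle\Omega')$ for local competitors $\Omega'$ [M, Part III]. We use the usual Riemannian form. Sequences with locally bounded $\Lambda$ subconverge in $L^1_{loc}$, and their boundaries converge locally in Hausdorff distance. In ambient dimension $N$, the boundary is $C^{1,\alpha}$ off a closed set of Hausdorff dimension at most $N-8$, which is empty if $N<8$. Near regular points of the limit, the boundaries converge as single $C^{1,\alpha}$ graphs.

**(I)** The real Atiyah–Singer families theorem [AS], [LM]. If $E^m$ is closed and spin and $\xi\in KO(P\times E)$, with $P$ a finite complex, then the $\xi$-twisted Clifford-linear Dirac family has index $\xi/[E]\in KO^{-m}(P)$.

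The proof has three parts. Section 3 makes $N$ functions arbitrarily slowly varying while moving them by only $O(\sqrt{\log N})$. Sections 4 and 5 show that slowly varying maps to a finite complex kill the fundamental class. Section 6 combines these facts, using that $\sqrt{\log N}$ is sublinear in the radius when $N$ grows exponentially.

## 2. Stretching a metric

For a metric $g$ and a 1-form $X$, put
$$S(g,X)=\mathrm{Scal}_g-2\operatorname{div}X-|X|^2 .$$
For exact $X$ this is Perelman's weighted scalar curvature. Expanding $\int|2d\psi-\psi X|^2\ge0$ gives
$$\int 4|d\psi|^2+\mathrm{Scal}\,\psi^2\ \ge\ \int S(g,X)\psi^2 \tag{2.1}$$
for compactly supported $\psi$.

A *profile* is a function $w(a)=\sqrt{1+a^2k(a^2)}$, with $k$ smooth and positive on $[0,\infty)$, such that $0<aw'/w\le1$ for $a>0$. The *graph profile* has $k=L^2$ constant. Given a smooth function $f$, set
$$a=|df|,\qquad v=1/w(a),\qquad \tau=\sqrt{1-v^2},\qquad T=v\sqrt{k}\,\nabla f,\qquad H=\operatorname{div}T+X(T).$$
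The *stretched pair* is
$$g'=g+k\,df^2,\qquad X'=X+d\log v .$$
It is smooth, and $g'^{-1}=g^{-1}-T\otimes T$.

Where $df\neq0$, write $\nu=\nabla f/a$, so that $T=\tau\nu$. A dot denotes differentiation along $\nu$, and $II$ is the second fundamental form of the level sets. The next lemma is a variant of the Schoen–Yau identity for Jang graphs.

**Lemma 2.1.** *Where $df\ne0$,*
$$S(g',X')-S(g,X)\ \ge\ |d\log v|_{g'}^2+\tau^2|II|^2+\dot\tau^2+H^2+2\tau\dot H. \tag{2.2}$$

*Proof.* Let $\top$ denote tangential quantities on level sets. Put $K=\operatorname{div}\nu+X(\nu)$ and $Y=X^\top-d^\top\log a$. The variation formula for mean curvature is
$$\nu(\operatorname{div}\nu)=-a\Delta^\top(1/a)-|II|^2-\mathrm{Ric}(\nu,\nu). \tag{2.3}$$
Together with the Gauss equation, it gives
$$S(g,X)=\mathrm{Scal}^\top-2\operatorname{div}^\top Y-|Y|^2-|d^\top\log a|^2-|II|^2-2\dot K-K^2 .$$
Stretching preserves $Y$ and the metrics of the level sets. It replaces $\nu,a,II,K$ by $v\nu,\ va,\ vII$ and $K'=vK+\dot v$. Since $H=\tau K+\dot\tau$ and $v^2+\tau^2=1$, expansion gives
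$$2\dot K+K^2-2v\dot K'-K'^2=H^2+2\tau\dot H+\dot\tau^2+\dot v^2 .$$
We have $d^\top\log v=-(aw'/w)\,d^\top\log a$, with $0\le aw'/w\le1$. Hence
$$|d^\top\log a|^2-|d^\top\log(va)|^2\ge|d^\top\log v|^2 .$$
Finally, $|d^\top\log v|^2+\dot v^2=|d\log v|^2_{g'}$. ∎

On the interior of $\{df=0\}$ the pair is unchanged and $H=0$. So the consequences of (2.2) below extend everywhere by continuity.

On a Galois cover of a closed manifold, call a tensor *bounded* if it and all its derivatives are bounded with respect to a lifted metric. A bounded metric must also be uniformly positive.

**Lemma 2.2.** *On such a cover, let $g,X,h$ and $b\ge1$ be bounded. Fix a profile, a smooth function $B$ of $a^2$ lying between two positive constants, and a diffeomorphism $p:(-D,D)\to\mathbb R$ with $p(0)=0$ and $\inf p'>0$. Then*
$$H=B\,b\,p(f-h) \tag{2.4}$$
*has a unique bounded solution with $\sup|f-h|<D$. It depends smoothly on parameters in the data.*

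*Proof.* In maximum principle arguments we may assume that suprema are attained: translate a maximizing sequence into a fundamental domain and pass to a smooth limit of all the data.

The equation is elliptic, since the derivative of $T$ with respect to $\nabla f$ has the positive eigenvalues $\tau'(a)$ and $\tau/a$. As $p'>0$, the maximum principle gives uniqueness.

For existence, replace $h$ by $sh$ with $0\le s\le1$, starting from $f=0$. At a maximum of $f-sh$, the left side of (2.4) is at most its value on the function $sh$. The reverse holds at a minimum. Thus $|p(f-sh)|\le C$.

At a positive maximum of $a$ we have $da=0$, $\nabla_\nu\nu=0$, $\ddot\tau\le0$ and $\Delta^\top(1/a)\ge0$. By (2.3), $\dot H=\ddot\tau+\tau\dot K\le C$ there. The equation gives
$$\dot H=B\big(\dot b\,p+b\,p'\,(a-s\dot h)\big).$$
Hence $a\le C$.

The equation is now uniformly elliptic. The Hölder gradient estimate and Schauder estimates bound all derivatives. The linearization has a uniformly negative zeroth-order coefficient, so it is invertible on bounded Hölder spaces. The continuity method and the implicit function theorem finish the proof. ∎

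## 3. Squeezing many functions

**Theorem 3.1.** *Let $g,X,h_1,\dots,h_N$ be bounded data on a Galois cover of a closed $n$-manifold, with $N\ge3$ and $|dh_i|\le1$. For every $\ell>0$ there are bounded $g'\ge g$, $X'$ and $f_1,\dots,f_N$ with*
$$S(g',X')\ge S(g,X)-1,\qquad |df_i|_{g'}\le\ell,\qquad |f_i-h_i|\le80\sqrt{(n+1)\log N}.$$
*The construction commutes with deck transformations and depends smoothly on parameters.*

*Proof.* **One function.** Put $\delta=1/N$ and $\beta=1/\log N<1$. Choose a smooth $w_0$ with $w_0=1$ on $[0,\frac14]$, $w_0\ge2a$ and $0\le aw_0'/w_0\le1$. Use the profile $w=\sqrt{w_0^2+\delta^2a^2}$. Then
$$|df|_{g'}=a/w\le\tfrac12,\qquad\text{and}\qquad \tau>\delta\ \Rightarrow\ a>\tfrac14 .$$
Given $\eta>0$ and $h$ with $|dh|\le1$, solve (2.4) with
$$b=1,\qquad B=(\tau^2+\delta^2)^{(1-\beta)/2},\qquad p'=\eta+\tfrac\beta2p^2 .$$
Then $|f-h|<\pi/\sqrt{2\eta\beta}$. Since $\delta^{-\beta}=e$, we have $\tau\le B\le e(\tau+\delta)$.

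Put $\theta=T(h)$, so that $|\theta|\le\tau$, and put $\kappa=\tau B_\tau/B\in[0,1-\beta]$. Differentiating the equation gives
$$\tau\dot H=\kappa H\dot\tau+Bp'(\tau a-\theta).$$
Also $\dot\tau^2+H^2+2\kappa H\dot\tau\ge\beta H^2$. Therefore (2.2) yields
$$S(g',X')-S(g,X)\ge\beta B^2p^2-B(2\eta+\beta p^2)(\theta-\tau a)_+\ge-2\eta B(\theta-\tau a)_+ .$$
If $\tau\le\delta$, the loss is at most $4e\eta\delta^2$. If $\tau>\delta$, a loss occurs only when $\tau<4\theta$, and it is then at most $16e\eta\theta^2$. In all cases,
$$S(g',X')\ge S(g,X)-50\eta\big(\delta^2+T(h)^2\big). \tag{3.1}$$

**One round.** Apply this step to $h_1,\dots,h_N$ in order, always using the current pair. The metrics increase, so all gradient bounds persist. The final inverse metric $g^{-1}-\sum T_i\otimes T_i$ is positive. Taking its trace with respect to $g$ gives
$$\sum_iT_i(h_i)^2\le\sum_i|T_i|_g^2\le n .$$
So the round halves all the gradient bounds and loses at most $50\eta(n+1)$, independently of $N$.

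**Iteration.** In round $j=0,1,\dots$, use $2^j$ times the current functions, take $\eta_j=2^{-j}/(100(n+1))$, and divide the results by $2^j$. The total loss is at most $1$. The total displacement is at most
$$\sum_{j\ge0}2^{-j/2}\pi\sqrt{50(n+1)\log N}\le80\sqrt{(n+1)\log N}.$$
Stop when the gradient bound is below $\ell$. Equivariance and smooth dependence follow from Lemma 2.2. ∎

## 4. Separating opposite faces of a cube

In this section $|\cdot|$ on $\mathbb R^k$ is the maximum norm.

**Proposition 4.1.** *For each $k\geq1$ there is $\varepsilon>0$ with the following property. Let $E$ be a closed manifold of dimension $m\le k+1$. Let $g$, $X$, a function $A$ and a map $h=(h^1,\dots,h^k)$ be smooth, with*
$$S(g,X)+A\ge4,\qquad |dh^l|\le\varepsilon .$$
*Let $Q$ be a relatively open and closed subset of $\{|h|\le3\}$ on which $A=0$. Then for every $R$ there are $g'\ge g$, $X'$ and $u:E\to\mathbb R^k$ such that*
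$$S(g',X')+A\ge3,\qquad |du^l|_{g'}\le1,$$
$$\pm u^l\ge R\ \text{ on }\{\pm h^l\ge3\},\qquad |u|\ge R\ \text{ on }Q .$$

*Proof.* Fix $p(s)=s/(1-s^2)^2$ on $(-1,1)$, and $C_0$ with $1\le p'\le C_0(1+p^2)$. Put
$$\varepsilon=\frac1{10k(C_0+2)},\qquad \kappa_j=4-j(2C_0+3)\varepsilon,\qquad V(g,b)=b^2+|d\log b|_g^2 .$$
Then $3\le\kappa_j\le4$ for $0\le j\le k$.

A *configuration of level $j$* is a sequence of smooth data on $E$,
$$g_i\ge g,\quad X_i,\quad b_i\ge1,\quad u_i=(u_i^1,\dots,u_i^j),\quad h_i=(h_i^{j+1},\dots,h_i^k),$$
with the following four properties.

**(a)** $S(g_i,X_i)+A\ge\kappa_jV(g_i,b_i)$, $\ |du_i^l|_{g_i}\le1$, and $|dh_i^l|_{g_i}\le\varepsilon b_i$.

**(b)** On $\{\pm h^l\ge3\}$ we have $\pm u_i^l\to\infty$ uniformly if $l\le j$, and $\pm h_i^l\ge3$ if $l>j$.

**(c)** There is a Riemannian $(m-j)$-manifold $(\Sigma,\bar g)$ without boundary, possibly empty or incomplete. There are open embeddings $e_i$ into $E$, whose domains exhaust $\Sigma\times\mathbb R^j$, such that in $C^\infty_{loc}$
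$$e_i^*g_i\to\bar g+dt^2,\quad e_i^*u_i\to t,\quad e_i^*b_i\to\bar b,\quad e_i^*h_i\to\bar h,\quad e_i\to\iota .$$
Here $\bar b,\bar h,\iota$ are independent of $t\in\mathbb R^j$, and $\bar b$ is proper on $\Sigma$.

**(d)** There is a compact $K\subset\Sigma$ such that, for each $R$ and all large $i$,
$$\{|u_i|\le R,\ |h_i|\le3\}\subset e_i\big(K\times[-R-1,R+1]^j\big).$$

The given data, with $b_i=1$ and $\Sigma=K=E$, form a configuration of level $0$.

Write $\bar V=V(\bar g,\bar b)$, and write $A$ also for $A\circ\iota$. Pass (2.1) to the limit and use test functions that vary slowly in $t$. This gives
$$\int_\Sigma4|d\psi|^2+(\mathrm{Scal}_{\bar g}+A)\psi^2\ge\kappa_j\int_\Sigma\bar V\psi^2,\qquad\psi\in C_c^\infty(\Sigma). \tag{4.1}$$

A configuration of level $k$ proves the proposition. Indeed, (c) and (d) then force $\Sigma=K$, and (b) gives $\iota(\Sigma)\subset\{|h|\le3\}$. So $\iota^{-1}(Q)$ is a closed manifold of dimension at most one on which $A=0$. Its characteristic function violates (4.1) unless it is empty. By (d) and the convergence $e_i\to\iota$, we get $|u_i|>R$ on $Q$ for large $i$.

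It remains to pass from level $j<k$ to level $j+1$. Put $s=m-j$.

**Step 1: a product weight.** On each component of $\Sigma$, fix a nonzero bump function $\varphi\ge0$. Solve the Dirichlet problems
$$\big(-4\Delta+\mathrm{Scal}_{\bar g}+A-(\kappa_j-\varepsilon)\bar V\big)\psi=\varphi$$
on an exhaustion. By (4.1), the solutions are positive, increase, and satisfy $\int\bar V\psi^2\le\int\varphi\psi$. So they converge. After multiplying by a constant on each component, we obtain $\psi>0$ such that $\mu=\psi^2\mathrm{vol}$ and $\bar X=2\,d\log\psi$ satisfy
$$S(\bar g,\bar X)+A\ge(\kappa_j-\varepsilon)\bar V,\qquad\int_\Sigma\bar V\,d\mu<\infty. \tag{4.2}$$

For any 1-forms $X,Y$ and any function $\vartheta$, completing a square gives
$$S(g,\cos^2\!\vartheta\,X+\sin^2\!\vartheta\,Y)\ge\cos^2\!\vartheta\,S(g,X)+\sin^2\!\vartheta\,S(g,Y)-4|d\vartheta|^2 .$$
Slow cutoffs in $\log\bar b$ and $t$ give compactly supported functions $\vartheta$ that equal $\pi/2$ on any prescribed compact set, with $|d\vartheta|^2/\bar V$ arbitrarily small. Use them to interpolate between $X_i$ and $e_{i*}\bar X$. We may thus assume that $e_i^*X_i=\bar X$ on each compact set for large $i$, at the cost of replacing $\kappa_j$ by $\kappa_j-2\varepsilon$ in (a).

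**Step 2: a graph.** For an integer $L\ge1$, use Lemma 2.2 and the graph profile to solve
$$H=b_i\,p(f-h_i^{j+1}) \tag{4.3}$$
on $(E,g_i,X_i)$. Call the solution $f_{i,L}$ and the stretched pair $(g',X')$. Since $T(f)\ge0$,
$$H^2+2T(H)\ge H^2+2H\,T(\log b_i)-2C_0\varepsilon(b_i^2+H^2)\ge-2T(\log b_i)^2-2C_0\varepsilon b_i^2 .$$
Moreover $V(g',b_i)=V(g_i,b_i)-T(\log b_i)^2$. So (2.2) gives
$$S(g',X')+A\ge(\kappa_{j+1}+\varepsilon)V(g',b_i)+|d\log v|^2_{g'}. \tag{4.4}$$

**Step 3: the limit $i\to\infty$.** We claim that $H$ is bounded on compact subsets of $\Sigma\times\mathbb R^j$, uniformly in $L$ and large $i$.

On a small ball $B_\rho(x_0)$, the function $Lf+\sqrt{\rho^2-\operatorname{dist}(x_0,\cdot)^2}$ has an interior maximum $x_1$. There $H(x_1)\le C/\rho$, and $f(x_0)\le f(x_1)$. By the form of $p$,
$$(f-h_i^{j+1})(x_0)\le1-c\sqrt\rho+C\rho .$$
Fix $\rho$ so small that the right side is less than $1$. The lower bound is symmetric, which proves the claim.

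By (E), for each $L$ a subsequence of $f_{i,L}\circ e_i$ converges smoothly on compact sets. The limit $f_L$ solves the limiting equation on $\Sigma\times\mathbb R^j$.

This solution is independent of $t$. To see this, let $y$ be the difference between $f_L$ and a translate of it, so $|y|\le2$. Subtract the two equations and test against $\eta\,\zeta^Py^{P-1}\,d\mu\,dt$. Here $P>j$ is even, $\zeta$ is a cutoff in $t$, and $\eta$ is a slow cutoff in $\log\bar b$. By (4.2) we can let $\eta\to1$ with $\int|d\eta|\,d\mu\to0$. Since $\nabla f\mapsto T$ is monotone, $|T|\le1$ and $\bar bp'\ge1$, we obtain
$$\int\zeta^Py^P\le2P\int\zeta^{P-1}|y|^{P-1}|d\zeta| .$$
Hölder's inequality gives $\int\zeta^Py^P\le(2P)^P\int|d\zeta|^P$. The right side tends to zero as $\zeta$ is dilated. Hence $y=0$.

**Step 4: the limit $L\to\infty$.** Since $\mu(\Sigma)<\infty$, we can choose $c_L\in[-1,1]$ with
$$\mu\{|f_L-c_L|\le L^{-1/2}\}\to0 .$$
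The graphs of $L(f_L-c_L)$ in $\Sigma\times\mathbb R$ have locally uniformly bounded mean curvature. Their subgraphs are therefore almost minimizing, by the divergence theorem applied to the vertically extended unit normal.

Pass to a subsequence along which $c_L$ and the subgraphs converge. By the choice of $c_L$, the limit is a cylinder $\Omega\times\mathbb R$. Write $\partial\Omega=\Sigma'\sqcup Z$, with $\Sigma'$ regular and $Z$ singular. By (R), $\dim Z\le s-8$. By (R), the equation and Schauder estimates, the graphs converge smoothly with multiplicity one near $\Sigma'\times\mathbb R$. If $s\le0$, the graphs leave every compact set and $\Sigma'=Z=\emptyset$.

Write the graphs as normal graphs over $\Sigma'\times\mathbb R$ and project them to $\Sigma$. This gives embeddings $e'_L$ into $\Sigma$, whose domains exhaust $\Sigma'\times\mathbb R$, and which converge to the projection onto $\Sigma'$. They pull back $L(f_L-c_L)$ to the $\mathbb R$-coordinate. They pull back $g_L=\bar g+L^2df_L^2$ to metrics converging to the product metric.

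We need a covering estimate of Cheeger–Naber type. On a compact subset of $Z$, an $r$-separated set has at most
$$C(\rho/r)^{s-15/2} \tag{4.5}$$
points in any ball of radius $\rho\ge r$.

To prove it, put $\gamma=s-13/2$. The singular set of a minimizer in $\mathbb R^{s+1}$ has zero $\gamma$-dimensional measure. So its part in the closed unit ball has a finite open cover by balls with $\sum r_a^\gamma<\frac12$. Blowing up and using (R), we find $\theta>0$ such that, locally, the part of $Z\times\mathbb R$ in any sufficiently small $\rho$-ball is covered by balls with $r_a\ge\theta\rho$ and $\sum r_a^\gamma\le\rho^\gamma/2$. Iterate, stopping each ball when its radius falls below $r$. At most $(\rho/\theta r)^\gamma$ balls result. Removing the factor $\mathbb R$ gives (4.5).

**Step 5: functions adapted to $Z$.** Let $\Delta_L=\Delta_{g_L}+\langle\bar X,d\,\cdot\rangle_{g_L}$. We construct nonnegative $\omega_L\in C_c^\infty(\Sigma)$, converging smoothly off $Z$, such that
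$$-\Delta_L\omega_L\ge8\omega_L^{5/3}-\varepsilon^5, \tag{4.6}$$
and such that, near each compact subset of $Z$ and for large $L$,
$$\omega_L^{1/3}\ge c\big/\big(\operatorname{dist}(\cdot,Z)+2^{-L}\big). \tag{4.7}$$
Distances here refer to $\bar g$. If $Z=\emptyset$, take $\omega_L=0$. Otherwise $s\ge8$.

Put $d_z=\operatorname{dist}(z,\cdot)$. The trace of $\bar g$ on a tangent plane of a graph is at least $s-1$, and the mean curvatures are locally bounded. Hence $\Delta_L(d_z^2/2)\ge s-\frac32$ near $z$, uniformly in $L$. Write $Z=\bigcup_{a\ge1}Z_a$, with $Z_a$ compact and contained in a small ball $U_a$. Choose the $U_a$ locally finite, and so small that this inequality holds on $U_a$ for all $z\in Z_a$.

With $\sigma=s-4$, the function $\varphi_{z,r}=r^{\sigma-3}(r^2+d_z^2)^{-\sigma/2}$ then satisfies
$$-\Delta_L\varphi_{z,r}\ge\tfrac\sigma2\,\varphi_{z,r}/(r^2+d_z^2)\quad\text{on }U_a .$$
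Sum these functions over $r=1,\frac12,\dots,2^{-L}$ and over $z$ in a fixed maximal $r$-separated subset of $Z_a$.

Put $\varrho=\operatorname{dist}(\cdot,Z_a)+2^{-L}$. By (4.5), scale $r$ contributes at most $Cr^{-3}$ if $r\ge\varrho$, and at most $C\varrho^{-3}(r/\varrho)^{1/2}$ if $r<\varrho$. A single term with $r$ comparable to $\varrho$ gives the corresponding lower bounds. So the sum is comparable to $\varrho^{-3}$, and $-\Delta_L$ of it is at least $c\varrho^{-5}$. The sums converge smoothly off $Z_a$.

Multiply by a fixed cutoff supported in $U_a$ and equal to $1$ near $Z_a$. The resulting functions satisfy
$$-\Delta_L\omega_{a,L}\ge c_a\omega_{a,L}^{5/3}-C_a .$$
Choose $\epsilon_a>0$ with $c_a\epsilon_a^{-2/3}\ge8\cdot2^a$ and $\sum\epsilon_aC_a\le\varepsilon^5$. Then $\omega_L=\sum_{a\le L}\epsilon_a\omega_{a,L}$ satisfies (4.7), and it satisfies (4.6) by convexity.

Next we move the remaining coordinates $\hat h=(\bar h^{j+2},\dots,\bar h^k)$ out of the cube near $Z\cap K$. If $Z\cap K=\emptyset$, put $\lambda=0$ and $y=0$. Otherwise $k-j-1\ge s-2>\dim Z$, so there is $y\notin\hat h(Z\cap K)$ with $|y|\le1$. Choose $\Lambda$ so large that
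$$|\hat h+\Lambda(\hat h-y)|>4\quad\text{on }Z\cap K. \tag{4.8}$$
Let $\lambda\in C_c^\infty(\Sigma,[0,\Lambda])$ be a smoothed logarithmic cutoff in $\varrho_0=\operatorname{dist}(\cdot,Z\cap K)$. It equals $\Lambda$ for $\varrho_0\le r^2$, vanishes for $\varrho_0\ge r$, and satisfies $|d\lambda|\le C/(\varrho_0|\log r|)$. Fix $r$ small. By (4.7), for all large $L$ and all $l\ge j+2$,
$$(1+\lambda)|d\bar h^l|+|\bar h^l-y^l|\,|d\lambda|<\tfrac\varepsilon2\,\omega_L^{1/3}\quad\text{on }\operatorname{supp}\lambda. \tag{4.9}$$

**Step 6: the new configuration.** It is indexed by the large $L$ in our subsequence. Choose cutoffs $\chi_L,\chi'_L$ on $\mathbb R^j$, with $\chi_L=1$ on $[-L,L]^j$ and $\chi_L'=1$ near $\operatorname{supp}\chi_L$. We take their first two derivatives sufficiently small, and then take $i=i(L)\ge L$ sufficiently large.

Transport compactly supported functions to $E$ by $e_i$. Use the metric $g'$ from Step 2, keep $u_i^1,\dots,u_i^j$, and set
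$$\omega=\varepsilon^3+\chi'_L\omega_L,\qquad b'=(b_i^2+\omega^{2/3})^{1/2},\qquad X''=X'+\tfrac12d\log\omega,$$
$$u^{j+1}=L(f_{i,L}-c_L),\qquad h'^{\,l}=h_i^l+\chi_L\lambda\,(h_i^l-y^l)\quad(l\ge j+2).$$

*Property (a).* Let $\Delta'=\Delta_{g'}+\langle X_i,d\,\cdot\rangle_{g'}$. By (4.6) and our choices,
$$-\Delta'\omega\ge8(\chi_L'\omega_L)^{5/3}-2\varepsilon^5\ge4\omega^{5/3}-10\varepsilon^5\ge(4\omega^{2/3}-\varepsilon)\omega .$$
With all norms taken in $g'$,
$$\begin{aligned}S(g',X'')&=S(g',X')-\Delta'\omega/\omega+\tfrac34|d\log\omega|^2-\langle d\log v,d\log\omega\rangle\\&\ge S(g',X')-|d\log v|^2+4\omega^{2/3}+\tfrac12|d\log\omega|^2-\varepsilon .\end{aligned}$$
On the other hand,
$$V(g',b')\le V(g',b_i)+\omega^{2/3}+\tfrac19|d\log\omega|^2 .$$
Since $\kappa_{j+1}\le4$, inequality (4.4) now gives $S(g',X'')+A\ge\kappa_{j+1}V(g',b')$. The gradient bounds follow from $g'=g_i+(du^{j+1})^2$ and (4.9).

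*Property (b).* Where $\pm h_i^{j+1}\ge3$ we have $\pm u^{j+1}\ge L$. Where $\pm h_i^l\ge3$ we have $\pm h'^{\,l}\ge\pm h_i^l$.

*Property (c).* Use $\Sigma'$ and the embeddings $e_i\circ(e_L'\times\mathrm{id})$. The convergence holds if $i(L)$ grows fast enough. The limit of $b'$ is proper on $\Sigma'$, because $\bar b$ is proper on $\Sigma$ and (4.7) holds.

*Property (d).* Suppose that all the new $u$-coordinates of a point are bounded by $R$, and that $|h'|\le3$ there. For large $L$, the inequalities just used for (b) give $|h_i|\le3$. So the point is $e_i(x,t)$ with $x\in K$ and $|t|\le R+1$. By the choice of $i(L)$, also $|L(f_L(x)-c_L)|\le R+1$.

Such points $x$ accumulate only on $K\cap\partial\Omega$. By (4.8), they avoid a fixed open neighbourhood $O$ of $Z\cap K$. Multiplicity-one convergence now gives (d), with any compact neighbourhood of $(K\cap\partial\Omega)\setminus O$ in $\Sigma'$. ∎

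## 5. Small maps kill the fundamental class

Let $Y$ be a finite simplicial complex in a Euclidean space, with a base vertex $*$. Let $E$ be a closed manifold of dimension $m\ge2$. A Lipschitz map $\Phi:E\to Y$ is *$\ell$-small* if, for some pair $(g,X)$,
$$|d\Phi|_g\le\ell\ \text{ a.e.},\qquad S(g,X)\ge1\ \text{ on }\Phi^{-1}(Y\setminus *).$$

**Theorem 5.1.** *There is $\ell=\ell(Y,m)>0$ such that every $\ell$-small map satisfies $\Phi_*[E]=0\in\tilde{\mathsf h}_m(Y)$.*

*Proof.* **Compression.** Suppose $Y$ has dimension $k\ge m-1$. Choose affine coordinates on an open $k$-simplex in which it contains $I=[-5,5]^k$. Extend the coordinates on $I$ to Lipschitz functions on $Y$, compose with $\Phi$, and smooth with error less than $1$. This gives $h:E\to\mathbb R^k$ with $|dh^l|\le C\ell$.

Rescale so that $S\ge5$ on $\Phi^{-1}(Y\setminus*)$. Choose a smooth $A$ vanishing on that set, with $S+A\ge4$ everywhere. For small $\ell$, apply Proposition 4.1 with $Q=\{|h|\le3\}\cap\Phi^{-1}(I)$ and $R=1/\ell$.

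Let $\hat u$ be $u/R$, truncated coordinatewise to $[-1,1]$. On $\Phi^{-1}(I)$ we have $|\hat u|=1$, and $\hat u^l=\pm1$ wherever $\pm\Phi^l\ge4$. On that set, replace $\Phi$ by
$$(1-t)\hat u+t\Phi,\qquad t=(|\Phi|-4)_+ .$$
The new map is homotopic to $\Phi$ and misses $(-1,1)^k$. Radial projection then gives a $C\ell$-small map missing the open simplex, with $C$ depending only on $Y$.

After finitely many such steps we may assume $\dim Y\le m-2$. This proves the theorem for homology. For such $Y$, the Atiyah–Hirzebruch spectral sequence shows that $\widetilde{ko}_m(Y)\to\widetilde{KO}_m(Y)$ is an isomorphism. It remains to prove vanishing in $KO$.

**A Callias argument.** By Spanier–Whitehead duality and Bott periodicity, there are a finite complex $P$ and a class $\xi\in KO(P\times Y,P\times*)$ such that the slant product with $\xi$ is injective on $\widetilde{KO}_m(Y)$.

Write $\xi=[\mathcal V]-[\mathbb R^a]$. Represent $\mathcal V$ by a projection-valued function that is smooth in the second variable on a Euclidean neighbourhood of $Y$, and constant for that variable in a neighbourhood $O$ of $*$. Fix a bump function $0\le\zeta\le1$ supported in $O$ and equal to $1$ near $*$. Smooth $\Phi$ so slightly that $S\ge1$ wherever $\zeta\circ\Phi\ne1$.

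For $z\in P$, let $\mathcal D_z$ be the Clifford-linear Dirac operator twisted by the graded bundle $\Phi^*\mathcal V_z\oplus\mathbb R^a$. The twisting curvature is at most $C\ell^2$. Over $\Phi^{-1}(O)$, interchanging the summands defines a parallel odd self-adjoint involution $\sigma$ that anticommutes with Clifford multiplication.

Following Cecchini and Zeidler, use the potential $\phi=\tan(\theta\,\zeta\circ\Phi)$, with $0<\theta<\pi/2$. It satisfies $|d\phi|\le C\ell(1+\phi^2)$. The Lichnerowicz formula, Kato's inequality and (2.1) give
$$\|(\mathcal D_z+\phi\sigma)\psi\|^2\ge\int\Big(\tfrac14S-C\ell^2+\phi^2-C\ell(1+\phi^2)\Big)|\psi|^2 .$$
For $\ell$ small, depending only on $Y$ and $m$, the bracket is positive wherever $S\ge1$. For $\theta$ close to $\pi/2$ it is positive elsewhere too. So the family $\mathcal D_z$ is homotopic to an invertible family. By (I), $\xi/\Phi_*[E]=0$. ∎

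## 6. From finite complexes to groups

The next argument is a geometric form of the descent principle used for the Novikov conjecture by Connes–Gromov–Moscovici, Carlsson–Pedersen and Ferry–Weinberger.

**Theorem 6.1.** *Let $M^n$ be closed, with maps $c:M\to B\Gamma$ and $\alpha:M\to J$, where $J$ is a finite pointed complex. Fix a metric $g_0$ and $q>0$. Suppose that for every $\ell>0$ there are $g\ge g_0$, $X$ and a Lipschitz map $\alpha'\simeq\alpha$ with*
$$|d\alpha'|_g\le\ell,\qquad S(g,X)\ge q\ \text{ on }\alpha'^{-1}(J\setminus*).$$
*Then $(c,\alpha)_*[M]=0\in\tilde{\mathsf h}_n(B\Gamma_+\wedge J)$.*

*Proof.* Rescale so that $q=3$. Since $M$ is compact, we may assume that $\Gamma$ is finitely generated. Let $\tilde M$ be the induced $\Gamma$-cover.

**Step 1: choices independent of $\ell$.** Choose a smooth equivariant partition of unity $(\phi_\gamma)_{\gamma\in\Gamma}$ on $\tilde M$, with compact supports. Choose a left-invariant word metric $\rho$ such that $\rho(\beta,\gamma)\le1$ whenever the supports of $\phi_\beta$ and $\phi_\gamma$ meet. Put
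$$\rho_\gamma(x)=\sum_\beta\phi_\beta(x)\rho(\beta,\gamma).$$
These functions have uniformly bounded gradients, and
$$|\rho_\beta-\rho_\gamma|\le\rho(\beta,\gamma)\le\rho_\beta+\rho_\gamma .$$
Fix a cutoff $\eta$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $r\ge1$, put $\eta_\gamma=r\,\eta(\rho_\gamma/r)$. Then $|d\eta_\gamma|_{g_0}\le C_1$, independently of $r$.

Let $P$ be the Rips complex whose simplices are the subsets of $\Gamma$ of diameter at most $4r$. **Since $\Gamma$ is torsion-free, it acts freely on the set of simplices.** So $Y=P/\Gamma$ is a compact polyhedron with a classifying map to $B\Gamma$. The equivariant map $F_0(x)=\sum\phi_\gamma(x)\gamma$ induces $\bar F_0:M\to Y$, through which $c$ factors up to homotopy.

Embed $Y$ piecewise linearly in some $\mathbb R^k$, with $k\ge2$. Let $U$ be the double of a compact smooth neighbourhood that retracts onto $Y$. It is a closed spin manifold, with the standard spin structure near $Y$, and it retracts onto $Y$. Its induced cover $\tilde U$ contains $P$ and has an equivariant retraction $\varpi:\tilde U\to P$.

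For a simplex $\sigma$ of $P$, let $O_\sigma$ be the preimage under $\varpi$ of the open star of its barycentre in the barycentric subdivision. For distinct simplices of equal dimension these sets are disjoint. Choose invariant smooth functions $\chi_j:\tilde U\to[0,1]$, supported in $\bigcup_{\dim\sigma=j}O_\sigma$, with $\max_j\chi_j=1$.

Choose a vertex of each simplex, equivariantly. For $z\in O_\sigma$ with $\dim\sigma=j$, let $v_j(z)\in\Gamma$ be the chosen vertex of $\sigma$. It is a vertex of the carrier of $\varpi(z)$, that is, of the smallest simplex containing that point.

On $\tilde M\times\tilde U$, define the $\Gamma$-invariant smooth functions
$$h_{j,\gamma}(x,z)=\chi_j(z)\,\eta_{v_j(z)\gamma}(x),\qquad0\le j\le\dim P,\quad\rho(1,\gamma)\le13r .$$
Their number $N$ is at most $e^{C_2r}$. (Add zero functions if $N<3$.) Thus
$$D:=80\,C_1\sqrt{(n+1)\log N}=O(\sqrt r).$$
**Fix $r$ so large that $r\ge2D+1$.** This fixes $P$, $Y$ and $U$.

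**Step 2: squeezing the fibres.** Given $\ell$, take $g,X,\alpha'$ from the hypothesis. For each $z$, apply Theorem 3.1 on $\tilde M$ to the functions $h_{j,\gamma}(\cdot,z)/C_1$, and multiply the results by $C_1$. We obtain a smooth equivariant family $(g_z,X_z)$, with $g_z\ge g$, and invariant functions $f_{j,\gamma}$, such that
$$S(g_z,X_z)\ge S(g,X)-1,\qquad|d_xf_{j,\gamma}|_{g_z}\le C_1\ell,\qquad|f_{j,\gamma}-h_{j,\gamma}|\le D .$$

The manifold $E=(\tilde M\times\tilde U)/\Gamma$ covers $M\times U$, and inherits its orientation or spin structure. Give $E$ the metric $g_z+\Lambda^2g_U$ and the 1-form $X_z$, extended by zero in the $U$-directions. As $\Lambda\to\infty$, the quantity $S$ of this pair converges to $S(g_z,X_z)$, and derivatives in the $U$-directions tend to zero. Both limits are uniform on compact sets.

Using barycentric coordinates, put
$$\delta(x,z)=\sum_\beta\varpi(z)_\beta\,\rho_\beta(x).$$
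The set $E_0=\{\delta\le8r\}/\Gamma$ is compact. For large $\Lambda$, the functions $f_{j,\gamma}$, the map $\alpha'$ and the projection to $U$ have derivatives $O(\ell)$ on $E_0$. Also $S\ge1$ on $E_0$ wherever $\alpha'\ne*$.

**Step 3: a slowly varying map to $P$.** Put $w_{j,\gamma}=(f_{j,\gamma}-D)_+$. Suppose $\delta(x,z)\le8r$, and choose $j$ and $\beta$ with $\chi_j(z)=1$ and $\phi_\beta(x)>0$. Then $\rho_{v_j(z)}(x)\le12r$ and $\rho_\beta(x)\le1$. So $\beta=v_j(z)\gamma$ for an allowed $\gamma$, and $h_{j,\gamma}(x,z)=r$. Hence $\sum w_{j,\gamma}\ge1$ on $\{\delta\le8r\}$.

On that set, define a convex combination of vertices by
$$F_1(x,z)=\frac{\sum w_{j,\gamma}\cdot\big(v_j(z)\gamma\big)}{\sum w_{j,\gamma}} .$$
If $w_{j,\gamma}>0$ then $h_{j,\gamma}>0$. So every vertex $\beta$ occurring in $F_1(x,z)$ or $F_0(x)$ has $\rho_\beta(x)<2r$, and these vertices span a simplex. Therefore $F_t=(1-t)F_0+tF_1$ is an equivariant homotopy in $P$. Moreover $|dF_1|\le C\ell$, with $C$ independent of $\ell$.

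**Step 4: collapsing onto the diagonal.** Fix a small closed cube $I\subset\mathbb R^k$ centred at $0$. For $y\in P$, the Euclidean coordinates define an embedded cube $y+I\subset\tilde U$. Take $I$ so small that the carriers of $y$ and $\varpi(z)$ share a vertex whenever $z\in y+I$. Then
$$z\in F_t(x,z)+I\quad\Longrightarrow\quad\delta(x,z)<6r .$$

Identify $S^k$ with $I/\partial I$. Define $\Phi_t:E\to Y_+\wedge S^k$ by
$$\Phi_t[x,z]=\big([F_t(x,z)],\ z-F_t(x,z)\big)$$
when $[x,z]\in E_0$ and $z\in F_t(x,z)+I$, and by $*$ otherwise. The last implication shows that this is a continuous homotopy, supported in the interior of $E_0$.

After a small smoothing of $F_0$, the map $\Phi_0$ is the Pontryagin–Thom collapse onto a tubular neighbourhood $M\times I$ of the graph of $F_0$, followed by $\bar F_0\wedge\mathrm{id}$. This neighbourhood has the product orientation or spin structure, because its coordinates come from $\mathbb R^k$.

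Replace $E$ by the double $\hat E$ of a compact smooth neighbourhood of $E_0$. Extend the maps by $*$, and extend the metric and 1-form from a neighbourhood of $E_0$ arbitrarily. Then
$$(\Phi_1\wedge\alpha')_*[\hat E]=(\Phi_0\wedge\alpha)_*[\hat E]$$
is, up to sign, the $k$-fold suspension of $(\bar F_0,\alpha)_*[M]$.

Choose a finite simplicial model of $Y_+\wedge S^k\wedge J$. Represent the quotient map from $Y\times I\times J$ by a piecewise linear map sending the collapsed subcomplex to $*$. These choices are independent of $\ell$, so $\Phi_1\wedge\alpha'$ is $C\ell$-small with $C$ independent of $\ell$. By Theorem 5.1, its class vanishes for small $\ell$. Desuspend, and map $Y$ to $B\Gamma$. ∎

## 7. Proofs of the main theorems

**Proof of Theorem A.** Apply Theorem 6.1 with $J=S^0$, with $\alpha$ constant at the non-base point, and with $X=0$. ∎

**Proof of Theorem B.** We first choose a function $h$, a number $c_0>0$, and an odd function $p:(-D,D)\to\mathbb R$, as for Gromov's $\mu$-bubbles.

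In case (a), let $h$ be a smooth approximation of the signed distance from $M$, with $|dh|\le2$. Choose $c_0,R_0>0$ so that $\mathrm{Scal}\ge R_0$ on $\{|h|\le2c_0\}$. Let $\chi$ be an even bump function supported in $[-c_0,c_0]$, with $0\le\chi\le1=\chi(0)$. Solve
$$8p'=R_0\chi+p^2,\qquad p(0)=0 .$$
The solution blows up at finite points $\pm D$. By completeness there is a compact band $W_0\supset M$ with $\pm h>D+c_0$ on $\partial_\pm W_0$.

In case (b), put $W_0=W$ and solve
$$2p'=\sigma+\tfrac{n+1}np^2,\qquad p(0)=0 .$$
Take $\sigma$ slightly less than $n(n+1)$, so that $2D=2\pi\sqrt{n/((n+1)\sigma)}$ is less than the width. Choose $h$ and $c_0$ with $|dh|\le1$ and $\pm h>D+c_0$ on $\partial_\pm W_0$.

Extend $g$ and $h$ smoothly to the double $\hat W$ of $W_0$, and extend $c$ by folding. Solve $H=p(f-h)$ with $X=0$ and the graph profile. We claim that $S(g',X')\ge q>0$ on $W_0\cap\{|f|\le c_0\}$, with $q$ independent of $L$.

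In case (a), inequality (2.2) gives on this set
$$S(g',X')\ge\mathrm{Scal}+p^2-4p'=\mathrm{Scal}-\tfrac12R_0\chi+\tfrac12p^2\ge\tfrac12\min\{R_0,\ p(c_0)^2\}.$$

In case (b), use $H=\dot\tau+\tau\operatorname{tr}II$ and $\dot\tau^2+\dot v^2=\dot\tau^2/v^2$. Cauchy–Schwarz gives
$$\tau^2|II|^2+\dot\tau^2+\dot v^2\ge H^2/(n+v^2).$$
Since $\tau\le1-v^2/2$, it follows from (2.2) that
$$S(g',X')\ge\mathrm{Scal}-\tau\sigma+\Big(1+\frac1{n+v^2}-\tau\,\frac{n+1}n\Big)p^2\ge n(n+1)-\sigma .$$
This proves the claim.

Define $\alpha_L:\hat W\to[-c_0,c_0]/\{\pm c_0\}=S^1$ to be $f$ on $W_0\cap\{|f|\le c_0\}$, and $*$ elsewhere. We have $\pm f>c_0$ on $\partial_\pm W_0$. So $\alpha_L$ is continuous, and it is homotopic to the collapse onto a collar of $M$. Also $g'\ge g$ and $|d\alpha_L|_{g'}\le1/L$. By Theorem 6.1, the suspension of $c_*[M]$ vanishes. ∎

**Proof of Theorem C.** Product metrics show that (1) implies (3)–(6). Theorem A gives (1)⇒(2), and (2)⇒(1) is the Stolz–Jung theorem. Theorem B gives (4)⇒(2) and (6)⇒(2).

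Under (3), Theorem A gives $c_*[M]\times[T^k]=0$ in $\mathsf h_{n+k}(B\Gamma\times T^k)$. Collapsing $T^k$ to $S^k$ and desuspending gives (2).

Under (5), completeness implies that the bands $M\times\{1\le|x|\le\rho\}$ have arbitrarily large width. Apply Theorem B(b) to the hypersurface $M\times S^1$ and the group $\Gamma\times\mathbb Z$. This gives $c_*[M]\times[S^1]=0$, and hence (2). ∎
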